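\documentclass[10pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\Lim}{Lim}
\newcommand{\Qp}{\mathbb Q_p}
\newcommand{\OK}{\mathcal O_K}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\g}{\mathfrak g}
\newcommand{\eps}{\varepsilon}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[theo]{Remark}
\newtheorem{deftn}[theo]{Definition}

\title{The Entropy of $p$-Adic Precision Lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the entropy of the precision lattice of a long product of random
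$p$-adic matrices, drawn from any finite Zariski dense set. Its growth rate is
the minimum of the entropy of the random walk and the sum of the gaps between
Lyapunov exponents. The result holds in every dimension, extends to other local
fields, and needs no Diophantine or separation hypothesis. We deduce the
Furstenberg entropy of the limit flag, an exact criterion for this flag to be
the Poisson boundary and, for $2\times 2$ matrices, the Hausdorff dimension of
the Furstenberg measure.
\end{abstract}

\section{Introduction}

Counting points on curves \cite{Ked} and computing isogenies \cite{LS} are two
of the many tasks that rely on $p$-adic numbers known to finite precision.
Caruso, Roe and Vaccon showed that precision is best described by a lattice,
which is propagated by differentials \cite{CRV14}. In \cite{CRV15} they tested
this method on long products of random matrices, where it saves most of the
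digits lost by coordinate-wise tracking. They also noted that lattices are
costly to store, and that such products are the basic objects of the theory of
random walks on homogeneous spaces. Both remarks lead to the same question: how
is the precision lattice of a long random product distributed?

The entropy of this lattice has two obvious upper bounds. One is the entropy of
the product itself. The other is the logarithm of the number of lattices with
the same Smith invariants. The problem is to decide whether anything else can
make the entropy drop. It is the nonarchimedean form of the dimension problem
for Furstenberg measures, a noncommutative counterpart of the exact overlaps
conjecture.

Over $\mathbb R$, Hochman and Solomyak \cite{HS}, building on \cite{Hoc}, solved
this problem for $2\times2$ matrices, assuming that distinct products of length
$n$ are at distance at least $e^{-Cn}$. Under similar separation hypotheses,
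Li, Pan and Xu \cite{LPX} treated real $3\times3$ matrices, and Rapaport and Ren
\cite{RR} treated complex $2\times2$ matrices. For self-similar measures on the
line, separation was recently removed by OpenAI \cite{OAI} and by Kittle and
Kogler \cite{KK}. Their proofs use a bound on sumsets which, as pointed out in
\cite{KK}, depends on commutativity. In this paper, we solve the problem over
nonarchimedean local fields, in all dimensions and without separation.

\smallskip
\noindent{\bf Main Results.}
Let $K$ be a nonarchimedean local field with ring of integers $\OK$ and residue
field $\mathbb F_q$. Let $d\geq2$, and let $M_1,M_2,\ldots$ be independent
matrices whose common law is a finitely supported measure on $\GL_d(K)$. If a
vector is known up to $\OK^d$, its image under $M_1\cdots M_n$ is known up to
the lattice
\[ L_n=M_1\cdots M_n\,\OK^d. \]
Write $\sigma_1(M)\leq\cdots\leq\sigma_d(M)$ for the valuations of the Smith
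invariants of $M$, and $H$ for Shannon entropy. We set
\[
h=\lim_{n\to\infty}\frac{H(M_1\cdots M_n)}n,\qquad
\lambda_i=\lim_{n\to\infty}\frac{\E\,\sigma_i(M_1\cdots M_n)}n,\qquad
v=\log q\cdot\sum_{i<j}(\lambda_j-\lambda_i).
\]
These limits exist because entropy is subadditive and each
$\sigma_1+\cdots+\sigma_i$ is superadditive. The numbers $-\lambda_i\log q$ are
the Lyapunov exponents. Let $\Gamma$ be the subgroup of $\PGL_d(K)$ generated by
the values of $M_1$.

\begin{theo}\label{th:main}
Assume that the characteristic of $K$ does not divide $d$, and that
\begin{enumerate}
\item[(i)] $\Gamma$ is Zariski dense in $\PGL_d$;
\item[(ii)] the numbers $\tr(M)\tr(M^{-1})$, for $M\in\Gamma$, generate a dense
subfield of $K$.
\end{enumerate}
Then
\[ \lim_{n\to\infty}\frac{H(L_n)}n=\min(h,v). \]
\end{theo}

For $K=\Qp$, the only hypothesis is (i). The theorem says that, up to $o(n)$
units of information, either the lattice determines the whole product, or it is
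uniformly distributed given its Smith invariants. The entries of the $M_i$ may
be transcendental, and distinct products may be arbitrarily close.

When $v>0$, the classes of the lattices $L_n$ converge almost surely to a point
$\xi$ at infinity of the Bruhat--Tits building. This point encodes the
Oseledets flag of the product, and its law $\nu$ is the \emph{Furstenberg
measure}.

\begin{theo}\label{th:flag}
Keep the hypotheses of Theorem \ref{th:main} and assume that $v>0$.
\begin{enumerate}
\item[(a)] The Furstenberg entropy of $\nu$ is $\min(h,v)$.
\item[(b)] The point $\xi$ realizes the Poisson boundary of the random walk on
the abstract group $\Gamma$ if and only if $h\leq v$.
\item[(c)] If $d=2$, the measure $\nu$ on $\mathbb P^1(K)$ has Hausdorff
dimension $\min(1,h/v)$.
\end{enumerate}
\end{theo}

Part (c) is the formula of Hochman and Solomyak, over $K$ and without
separation. Part (b) should be compared with \cite{BS}, where the Poisson
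boundary for rational matrices is described by the flags at all places together.
We make no claim about the absolute continuity of $\nu$.

\smallskip
\noindent{\bf Organization of the paper.}
The proof estimates in two ways how much a lattice $L_N$, for $N\gg n$, reveals
about the deep digits of $M_1\cdots M_n$. Section \ref{sec:entropy} shows by
counting that it reveals $o(n)$ units of information. Section \ref{sec:pert}
shows that, if the entropy rate of $L_n$ is less than $v$, it reveals a fixed
proportion of the entropy of these digits. The hard case is that of digits
which rarely differ from their most likely value. It is treated in Section
\ref{ssec:rare} by random conjugation, which takes the place of the sumset bound
of \cite{OAI,KK}. The two theorems are deduced in Section \ref{sec:products}.
The appendix contains the proof of Proposition \ref{prop:span}.

\smallskip
\noindent{\bf Notation.}
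We fix a uniformizer $\pi$, with $\val(\pi)=1$ and $|\pi|=q^{-1}$. Logarithms are
natural. We write $I$ for mutual information and $D$ for Kullback--Leibler
divergence. For probability measures $P,P'$ on a countable set and $t\geq0$, we
put
\[ d_t(P,P')=\sum_z\max\big(P(z)-e^tP'(z),\,0\big), \]
so that $d_0$ is the total variation distance. Applying the same Markov kernel
to $P$ and $P'$ cannot increase $d_t$. We use the following standard facts
\cite{CT}. For every event $E$,
\begin{equation}\label{eq:KL}
D(P\Vert P')\geq2\,d_0(P,P')^2,\qquad
D(P\Vert P')\geq P(E)\log\frac1{P'(E)}-\log2.
\end{equation}
If $y$ has law $\bar P$ and conditional law $P_u$ given $u$, then for every $P'$,
\begin{equation}\label{eq:MI}
I(u;y)=\E\,D(P_u\Vert\bar P)\leq\E\,D(P_u\Vert P').
\end{equation}
Finally, for a bounded sequence $(a_N)$, we denote by $\Lim a_N$ the limit of
its Ces\`aro means along a fixed nonprincipal ultrafilter. This operator always
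acts on the index $N$. It is linear, positive and shift invariant, and
$\Lim a_N^2\geq(\Lim a_N)^2$.

\section{The entropy of precision data}\label{sec:entropy}

This section reduces the problem to $\PGL_d(K)$ and collects the estimates that
hold whatever the entropy of $L_n$ may be.

\subsection{Lattices and congruence subgroups}

Set $G=\PGL_d(K)$. It acts on the set of lattices of $K^d$ up to scaling. Let
$o$ be the class of $\OK^d$, let $g_i$ be the image of $M_i$ in $G$, and put
\[ w_n=g_1\cdots g_n,\qquad x_n=w_no. \]
The determinant of $M_1\cdots M_n$ takes polynomially many values. Together with
$x_n$ it determines $L_n$, and together with $w_n$ it leaves at most $d$ choices
for $M_1\cdots M_n$. Hence $H(L_n)=H(x_n)+O(\log n)$ and $H(w_n)/n\to h$. We
denote by $S$ the set of values of $g_1$ and by $\mu_0$ the least of their
probabilities.

Let $G_0$ be the image of $\GL_d(\OK)$ in $G$, which is the stabilizer of $o$.
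For $k\geq1$, let $G_k$ be the image of $1+\pi^kM_{d,d}(\OK)$. These subgroups
are normal in $G_0$ and have trivial intersection. We have
$[G_k:G_{k+1}]\leq Q$ with $Q=q^{d^2-1}$. The function
$|g|=\sigma_d(g)-\sigma_1(g)$ on $G$ is subadditive and symmetric, and
\begin{equation}\label{eq:conj}
g^{-1}G_k\,g\subset G_{k-|g|}\qquad\text{for }k\geq|g|.
\end{equation}
We fix an integer $A\geq1$ such that $|g|\leq A$ for all $g\in S$.

Let $\g=M_{d,d}(K)/K$ be the space of matrices modulo scalar matrices, and let
$\g_0$ be the image of $M_{d,d}(\OK)$. An element of $\g_0\setminus\pi\g_0$ is
called \emph{primitive}. Conjugation by $g^{\pm1}$ maps $\g_0$ into
$\pi^{-|g|}\g_0$. For $1\leq a\leq b\leq2a$, the map $X\mapsto1+X$ induces a
group isomorphism
\begin{equation}\label{eq:lin}
\pi^a\g_0/\pi^b\g_0\simeq G_a/G_b.
\end{equation}
For $k\geq1$, an element of $G_k\setminus G_{k+1}$ has the form $u=1+\pi^kX$
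with $X$ primitive, and then $g^{-1}ug=1+\pi^kg^{-1}Xg$.

\subsection{A bound on mutual information}

Call the vector $(\sigma_i(g)-\sigma_1(g))_i$ the \emph{type} of $g$, and of any
pair $(g'o,g'go)$. The orbit $G_0go$ is the set of all $x$ such that $(o,x)$ has
the type of $g$. Its cardinality is
$q^{\sum_{i<j}(\sigma_j(g)-\sigma_i(g))}$ up to a bounded factor
\cite[Ch.~V, \S2]{Mac}. Therefore $V_n=\E\log\#(G_0x_n)$ satisfies $V_n/n\to v$.

\begin{prop}\label{prop:limit}
The limit $h_L=\lim H(x_n)/n$ exists and $h_L\leq\min(h,v)$. Moreover
\[ \Lim I(w_n;x_N)=nh_L\qquad\text{and}\qquad\Lim H(x_n\mid x_N)=o(n). \]
\end{prop}

\begin{proof}
Fix $g,g'\in G$. For a class $x$, let $c(x)$ be the number of classes $y$ such
that $(o,y)$ has the type of $g$ and $(y,x)$ has the type of $g'$. The function
$c$ is $G_0$-invariant and its sum is $\#(G_0go)\cdot\#(G_0g'o)$. Thus
\[ c(x)\leq\#(G_0go)\cdot\#(G_0g'o)\,/\,\#(G_0x). \]
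We apply this with $g=w_n$, $g'=w_n^{-1}w_{n+N}$ and $x=x_{n+N}$. The types of
$g'$ and of $w_{n+N}$ differ by at most $An$ in each coordinate. So, given
$x_{n+N}$, there are at most $(2An+1)^{2d}$ possibilities for the types of $g$
and $g'$. We get
\begin{equation}\label{eq:between}
H(x_n\mid x_{n+N})\leq V_n+V_N-V_{n+N}+2d\log(2An+1).
\end{equation}
The Ces\`aro limit of $V_{n+N}-V_N$ is $nv$, which gives the last assertion.

Given $w_n$, the class $x_{n+N}$ is a translate of a copy of $x_N$. Hence
\begin{equation}\label{eq:incr}
H(x_{n+N})-H(x_N)=I(w_n;x_{n+N})\geq H(x_n)-H(x_n\mid x_{n+N}).
\end{equation}
Inserting \eqref{eq:between} and summing over $N$ in a residue class modulo $n$,
we find
\[ \liminf_{N\to\infty}\frac{H(x_N)}N\geq
\frac{H(x_n)-V_n-2d\log(2An+1)}n+v. \]
Taking the upper limit in $n$ shows that $h_L$ exists. The equality in
\eqref{eq:incr} then gives $\Lim I(w_n;x_N)=nh_L$. Finally $H(x_n)\leq H(w_n)$
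and $H(x_n)\leq V_n+O(\log n)$.
\end{proof}

It follows that distant lattices say almost nothing about the deep digits of
$w_n$, even when the next factors are disclosed.

\begin{prop}\label{prop:invisible}
Let $r=r(n)$ be a positive integer with $r=O(n)$, and put
$T=(w_nG_{4Ar},\,g_{n+1},\ldots,g_{n+2r})$. Then $\Lim I(w_n;x_N\mid T)=o(n)$.
\end{prop}

\begin{proof}
Set $n'=n+2r$. By \eqref{eq:conj}, the group $G_{4Ar}$ fixes
$g_{n+1}\cdots g_{n'}o$, so $T$ determines $x_{n'}$. The pair $(w_n,T)$
determines $w_{n'}$ and is independent of the later factors. Thus, for
$N\geq n'$,
\[ I(w_n;x_N\mid T)=I(w_{n'};x_N)-I(T;x_N)
\leq I(w_{n'};x_N)-H(x_{n'})+H(x_{n'}\mid x_N). \]
We conclude by Proposition \ref{prop:limit}.
\end{proof}

\subsection{Conjugates of a tangent vector}

In this subsection, we assume the hypotheses of Theorem \ref{th:main} and that
$\Gamma$ is unbounded. These assumptions enter the proof only through the next
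two propositions.

Since the characteristic does not divide $d$, the adjoint representation $\Ad$
of $\PGL_d$ on $\g$ is absolutely irreducible. As $\PGL_d$ is connected, every
subgroup of finite index of $\Gamma$ is Zariski dense, and so acts absolutely
irreducibly too. The following result is proved in Appendix \ref{app}.

\begin{prop}\label{prop:span}
There is an integer $\ell\geq1$ with the following property. For every primitive
$X$, there is an integer $b\in[0,\ell]$ such that each element of
$\pi^{-b-A}\g_0$ is congruent modulo $\pi^{-b}\g_0$ to a sum of at most $\ell$
terms $\pm w^{-1}Xw$, where each $w$ is a product of at most $\ell$ elements of
$S$.
\end{prop}

\begin{prop}\label{prop:conjentropy}
There are constants $c_0>0$ and $m_0,R_0\geq1$ such that, for all primitive $X$
and all $m\geq m_0$,
\[ H\big(w_m^{-1}Xw_m\bmod\pi^{Am+R_0}\g_0\big)\geq c_0m. \]
\end{prop}

\begin{proof}
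We first recall Furstenberg's argument \cite{Fur} that $\Gamma$ preserves no
probability measure $\tau$ on $\mathbb P(\g)$. Take $\gamma_j\in\Gamma$ with
$|\gamma_j|\to\infty$. Along a subsequence, suitable multiples of $\Ad\gamma_j$
tend to a nonzero singular map $\varphi$, and $\gamma_j(\ker\varphi)$ tends to a
subspace $W$. An invariant $\tau$ is then carried by
$\mathbb P(\operatorname{im}\varphi)\cup\mathbb P(W)$, so it charges a proper
subspace. Among the charged subspaces of least dimension, those of largest mass
form a finite nonempty $\Gamma$-invariant set. This contradicts irreducibility
for subgroups of finite index.

Let $\delta_R(\tau,\tau')$ be the total variation distance between the images of
$\tau$ and $\tau'$ in the finite set $\mathbb P(\g_0/\pi^R\g_0)$. It is weakly
continuous, and nondecreasing in $R$. By compactness of the space of probability
measures, there are $R_0$ and $c>0$ such that
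\[ \max_{g\in S}\delta_{R_0}(g^{-1}\tau,\tau)\geq c\qquad\text{for every }\tau. \]

Put $X_j=w_j^{-1}Xw_j$. Let $\tau_j$ be the law of its class in
$\mathbb P(\g)$, and let $Y_j$ be the image of this class in
$\mathbb P(\g_0/\pi^{R_0}\g_0)$. Applying the last inequality to the mean of
$\tau_0,\ldots,\tau_{m-1}$, we find $g\in S$ with
\[ \sum_{j=1}^m\delta_{R_0}(g^{-1}\tau_{j-1},\tau_j)\geq cm-1. \]
By \eqref{eq:KL} and \eqref{eq:MI}, we have
$I(g_j;Y_j)\geq2\mu_0\,\delta_{R_0}(g^{-1}\tau_{j-1},\tau_j)^2$. For
$m\geq2/c$, the Cauchy--Schwarz inequality now gives
$\sum_jI(g_j;Y_j)\geq\mu_0c^2m/2$.

Let $Z=X_m\bmod\pi^{Am+R_0}\g_0$. Together with $g_{j+1},\ldots,g_m$, it
determines $X_j$ modulo $\pi^{Aj+R_0}\g_0$. Since $X_j\notin\pi^{Aj+1}\g_0$, this
determines $Y_j$. The pair $(g_j,Y_j)$ is independent of the later factors, so
\[ H(Z)=\sum_{j=1}^mI(g_j;Z\mid g_{j+1},\ldots,g_m)\geq\sum_{j=1}^mI(g_j;Y_j).
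\qedhere \]
\end{proof}

\section{Perturbations}\label{sec:pert}

\emph{Throughout this section, we assume the hypotheses of Theorem \ref{th:main}
and that $h_L<v$.} Then $v>0$, so $\Gamma$ is unbounded. Our goal is Proposition
\ref{prop:decode}: if $u$ is a random element of $G$ close to the identity, then
observing $ux_N$ reveals a fixed proportion of the entropy of $u$.

\subsection{Detecting a given perturbation}

For $m,s\geq0$ and $N\geq m$, let $\theta_{m,s}$ be the law of
$(g_1,\ldots,g_m,bx_N)$, where $b$ is an independent Haar random element of
$G_s$. In words, we disclose $m$ factors and blur the lattice beyond depth $s$.
This finitely supported measure depends on $N$, which we omit from the notation.
We let $G$ act on the last coordinate. For $u\in G_0$, normality of $G_s$ shows
that $u\theta_{m,s}$ is the law of $(g_1,\ldots,g_m,bux_N)$. It depends only on
the coset $uG_s$. We set
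\[ \Delta^t_{m,s}(u)=\Lim d_t(u\theta_{m,s},\theta_{m,s}). \]
For $t=0$, this function of $u$ is subadditive and symmetric, and it vanishes on
$G_s$.

\begin{lem}\label{lem:transport}
If $m'+j\leq m$, $0\leq s'\leq s-Aj$ and $u\in G_{Aj}$, then
$\Delta^t_{m,s}(u)\geq\E\,\Delta^t_{m',s'}(w_j^{-1}uw_j)$.
\end{lem}

\begin{proof}
The factors $g_1,\ldots,g_j$ have the same law under $u\theta_{m,s}$ and
$\theta_{m,s}$, so $d_t$ is the average of its values for the conditional laws.
Fix these factors. Apply $w_j^{-1}$ to the lattice, then a Haar random element
of $G_{s'}$, and keep only the factors $g_{j+1},\ldots,g_{j+m'}$. By
\eqref{eq:conj}, we have $w_j^{-1}G_sw_j\subset G_{s'}$ and
$w_j^{-1}uw_j\in G_0$. So the two conditional laws become
$w_j^{-1}uw_j\,\theta_{m',s'}$ and $\theta_{m',s'}$, with $N-j$ in place of $N$.
This operation does not increase $d_t$, and $\Lim$ is shift invariant.
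\end{proof}

The next proposition shows that a lack of entropy is felt at \emph{every} depth,
and not only at most depths. The computation is close in spirit to the way
Ledrappier relates entropy and dimension \cite{Led}.

\begin{prop}\label{prop:defect}
For every $k\geq A$, there is $u\in G_{k-A}$ with
$\Delta^0_{0,k}(u)\geq(v-h_L)\,Q^{-A}$.
\end{prop}

\begin{proof}
Let $H_k(N)$ be the entropy of $\theta_{0,k}$. We have $H_0(N)=V_N+O(\log N)$ and
$|H_k(N)-H_0(N)|\leq k\log Q$, so $H_k(N)/N\to v$.

Let $b$ be Haar random in $G_k$. Given $g_1=g$, the entropy of $bx_{N+1}$ equals
that of $g^{-1}bg\,x_N$. It is at most $H_{k-A}(N)$, by \eqref{eq:conj} and the
concavity of entropy. Therefore
\[ H_k(N+1)-H_{k-A}(N)\leq I(g_1;bx_{N+1})\leq I(g_1;x_{N+1}). \]
Taking Ces\`aro means and using Proposition \ref{prop:limit}, we obtain
\[ \Lim\big(H_{k-A}(N)-H_k(N)\big)\geq v-h_L. \]

Put $P=\theta_{0,k}$ and $\bar P=\theta_{0,k-A}$. Then $\bar P$ is the mean of
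the $uP$ for $u\in G_{k-A}/G_k$. In particular it is $G_{k-A}$-invariant and
$P\leq Q^A\bar P$. Using $\log x\leq x-1$, we get
\[ H_{k-A}(N)-H_k(N)=D(P\Vert\bar P)
\leq\sum_z\frac{P(z)}{\bar P(z)}\big(P(z)-\bar P(z)\big)\leq Q^Ad_0(P,\bar P). \]
Since $d_0(P,\bar P)$ is at most the mean of the $d_0(uP,P)$, the result follows
by applying $\Lim$.
\end{proof}

We now pass from one perturbation to all of them. Set $R=A\ell$, where $\ell$ is
given by Proposition \ref{prop:span}.

\begin{prop}\label{prop:detect}
There is $c_1>0$ such that $\Delta^0_{\ell,k+R}(u)\geq c_1$ for all $k\geq4R$
and all $u\in G_k\setminus G_{k+1}$.
\end{prop}

\begin{proof}
Write $u=1+\pi^kX$ with $X$ primitive, and let $b$ be as in Proposition
\ref{prop:span}. Proposition \ref{prop:defect} provides $u'\in G_{k-b-A}$ with
$\Delta^0_{0,k-b}(u')\geq(v-h_L)Q^{-A}$. The isomorphism \eqref{eq:lin} applies
to $G_{k-2R}/G_{k-b}$. It shows that $u'$ is, modulo $G_{k-b}$, a product of at
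most $\ell$ elements $(w^{-1}uw)^{\pm1}$. By subadditivity, one of these $w$
satisfies
\[ \Delta^0_{0,k-b}(w^{-1}uw)\geq(v-h_L)\,Q^{-A}/\ell. \]
This $w$ is a product of $j\leq\ell$ elements of $S$, so
$\Prob(w_j=w)\geq\mu_0^\ell$. We conclude by Lemma \ref{lem:transport}.
\end{proof}

\subsection{Frequent digits}

\begin{deftn}
Let $u$ be a random variable with finitely many values in $G_0$. A \emph{node of
depth $k$} is a coset $\alpha$ of $G_k$ with $\Prob(u\in\alpha)>0$. Its
\emph{children} are the nodes of depth $k+1$ that it contains. We choose a child
$\alpha_1$ of largest probability, and define inductively $\alpha_0=\alpha$ and
$\alpha_{j+1}=(\alpha_j)_1$. We set
\[ \eps(\alpha)=\Prob(u\notin\alpha_1\mid u\in\alpha),\qquad
W(\alpha)=\Prob(u\in\alpha)\,\eps(\alpha), \]
and call $W(\alpha)$ the \emph{weight} of $\alpha$.
\end{deftn}

Weights are the ultrametric version of the mass of fair pairs used in
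\cite{Var,OAI} and of the variance energy of \cite{KK}. As in these works, weight
can be converted into information.

\begin{prop}\label{prop:frequent}
There is $c_2>0$ with the following property. Let $u$ take finitely many values
in $G_{4R}$, and let $z$ be independent of $u$ with law $\theta_{\ell,s}$. Then
\[ \Lim I(u;uz)\geq c_2\sum_{\alpha\text{ of depth}\,\leq\,s-R}W(\alpha). \]
\end{prop}

\begin{proof}
Nodes of depth less than $4R$ have weight zero. Let $\alpha$ have depth
$k\in[4R,s-R]$, and condition on $u\in\alpha$. After blurring $uz$ by $G_{k+R}$,
its law given $u$ is $u\theta$ with $\theta=\theta_{\ell,k+R}$, and this law
depends only on $uG_{k+R}$. Let $\bar P=\E\,u\theta$ and let $u'$ be an
independent copy of $u$. By \eqref{eq:KL}, \eqref{eq:MI} and the triangle
inequality,
\[ I(uG_{k+R};uz\mid u\in\alpha)\geq2\,\E\,d_0(u\theta,\bar P)^2
\geq\tfrac12\,\E\,d_0(u\theta,u'\theta)^2. \]
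With probability at least $\eps(\alpha)$, the elements $u$ and $u'$ lie in
different children, and then $u'^{-1}u\in G_k\setminus G_{k+1}$. By Proposition
\ref{prop:detect}, the $\Lim$ of the right-hand side is at least
$c_1^2\eps(\alpha)/2$. We multiply by $\Prob(u\in\alpha)$ and sum over $\alpha$.
The chain rule gives $\sum_kI(uG_{k+R};uz\mid uG_k)\leq R\cdot I(u;uz)$, so we
may take $c_2=c_1^2/(2R)$.
\end{proof}

\subsection{Rare digits}\label{ssec:rare}

At a node with $\eps(\alpha)=\eps$, the entropy of the child is at most
\begin{equation}\label{eq:child}
\eps\log\frac1\eps+(1-\eps)\log\frac1{1-\eps}+\eps\log Q.
\end{equation}
When $\eps$ is small this has order $\eps\log(1/\eps)$, whereas Proposition
\ref{prop:frequent} only recovers a multiple of $\eps$. Without separation, all
the entropy might be carried by such nodes. To recover the logarithm, we show
that looking $O(m)$ digits further gives, with probability bounded below, a
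likelihood ratio that is exponential in $m$.

\begin{prop}\label{prop:rare}
There are constants $c_3,\eta>0$ and $m_1\geq1$ such that, for all $m\geq m_1$,
$k\geq4Am$ and $u\in G_k\setminus G_{k+1}$,
\[ \Delta^{c_3m}_{m+\ell,\,k+3Am}(u)\geq\eta. \]
\end{prop}

\begin{proof}
We take $m$ large, independently of $k$ and $u$. Write $u=1+\pi^kX$. The random
element $u'=w_m^{-1}uw_m$ lies in $G_{k-Am}\subset G_{4R}$. Put $s=k+2Am$ and
$\theta=\theta_{\ell,s}$, and let $z$ be independent of $u'$ with law $\theta$.
We estimate $I(u';u'z)$ from both sides.

By \eqref{eq:lin}, the coset $u'G_{k+Am+R_0}$ determines $w_m^{-1}Xw_m$ modulo
$\pi^{Am+R_0}\g_0$. By Proposition \ref{prop:conjentropy}, its entropy is at
least $c_0m$. This entropy comes from the nodes of $u'$ whose depth lies in
$[k-Am,\,k+Am+R_0)$. There are at most $3Am$ such depths, and all are at most
$s-R$. For any $\kappa>0$, the quantity \eqref{eq:child} is at most
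$\eps(\kappa+\log Q)+e^{-\kappa}$. Summing over these nodes, we get
\[ c_0m\leq(\kappa+\log Q)\sum_\alpha W(\alpha)+3Am\,e^{-\kappa}. \]
Choose $\kappa$ with $3Ae^{-\kappa}\leq c_0/2$. Proposition \ref{prop:frequent}
then yields a constant $c_3>0$ such that
\begin{equation}\label{eq:lower}
\Lim I(u';u'z)\geq2c_3m.
\end{equation}

Now set $t=c_3m$ and $P'=\frac12(\theta+\theta_{\ell,k-Am})$. Let $P=u'\theta$
for some value of $u'$. Where $P\leq2e^t\theta$, we have $P\leq4e^tP'$. The set
where $P>2e^t\theta$ has $P$-measure at most $2d_t(P,\theta)$, and everywhere
$P\leq2Q^{3Am}P'$. Hence
\[ D(P\Vert P')\leq t+\log4+6Am\log Q\cdot d_t(P,\theta). \]
Combining this with \eqref{eq:MI} and \eqref{eq:lower}, we find
\[ \E\,\Delta^t_{\ell,s}(u')\geq\frac{c_3m-\log4}{6Am\log Q}. \]
The right-hand side is bounded below by a positive constant for large $m$. We
conclude by Lemma \ref{lem:transport} with $j=m$.
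\end{proof}

\subsection{Recovering a random perturbation}

\begin{prop}\label{prop:decode}
For every $\beta>0$, there is a constant $C$ with the following property. Let
$r\geq\ell$ be an integer. Let $u$ be a random variable, independent of the
$g_i$, whose values lie in a single left coset of $G_{4Ar}$ and each have
probability at least $e^{-r/\beta}$. Put $y=(g_1,\ldots,g_{2r},ux_N)$. Then
\[ H(u)\leq C\cdot\Lim I(u;y). \]
\end{prop}

\begin{proof}
The letter $C$ denotes various constants that do not depend on $r$ or $u$. After
a translation, we may assume that $u\in G_{4Ar}$. For any $m\leq2r$ and any $s$,
forgetting factors and blurring turns $y$ into a variable whose law given $u$ is
$u\theta_{m,s}$. Let $W$ be the sum of all the weights. Proposition
\ref{prop:frequent}, applied with $s$ large, gives
\begin{equation}\label{eq:W}
c_2W\leq\Lim I(u;y).
\end{equation}

For a node $\alpha$ with $\eps=\eps(\alpha)>0$, we put $\rho=\log(1/\eps)$ and
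$m=\lfloor\beta\rho\rfloor$. Since $\eps\geq e^{-r/\beta}$, we have $m\leq r$. We
say that $\alpha$ is \emph{isolated} if
\[ m\geq m_1\qquad\text{and}\qquad
\Prob(u\in\alpha_{3Am}\mid u\in\alpha)\geq1-\sqrt\eps. \]

We reveal $u$ step by step, starting from the node $G_{4Ar}$. Suppose that the
current node $\alpha$ has depth $k$. If $\alpha$ is isolated and
$u\notin\alpha_1$, the next node is $Z_\alpha=uG_{k+3Am}$. In all other cases it
is $Z_\alpha=uG_{k+1}$. We stop when the current node contains a single value of
$u$. A node that can be visited is visited exactly when it contains $u$. Summing
over such nodes, the chain rule gives
\begin{equation}\label{eq:chain}
\begin{aligned}
H(u)&=\sum_\alpha\Prob(u\in\alpha)\,H(Z_\alpha\mid u\in\alpha),\\
I(u;y)&=\sum_\alpha\Prob(u\in\alpha)\,I(Z_\alpha;y\mid u\in\alpha).
\end{aligned}
\end{equation}
Nodes with $\eps=0$ contribute nothing. At any other node, $Z_\alpha$ equals
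$\alpha_1$ with conditional probability $1-\eps$, and takes at most $Q^{3Am+1}$
values. Thus $H(Z_\alpha\mid u\in\alpha)\leq C\eps(\rho+1)$, and
\begin{equation}\label{eq:Hu}
H(u)\leq CW+C\sum_\alpha W(\alpha)\,\rho(\alpha).
\end{equation}
We split the last sum into two parts.

\smallskip
\noindent{\bf Nodes that are not isolated.}
If $m<m_1$ then $\rho\leq m_1/\beta$, so these nodes contribute at most $CW$.
Otherwise
\[ \sqrt\eps\;\Prob(u\in\alpha)<\Prob(u\in\alpha\setminus\alpha_{3Am})
=\sum_{j<3Am}W(\alpha_j). \]
For $j<3Am$ we have $j+1\leq3A\beta\rho$, and $\rho^3e^{-\rho/2}$ is bounded.
Therefore
\[ W(\alpha)\rho\leq\rho\,e^{-\rho/2}\sum_{j<3Am}W(\alpha_j)
\leq C\sum_{j\geq0}\frac{W(\alpha_j)}{(j+1)^2}. \]
For each $j$, the map $\alpha\mapsto\alpha_j$ is injective. So these nodes also
contribute at most $CW$.

\smallskip
\noindent{\bf Isolated nodes.}
Let $\alpha$ be isolated, of depth $k$. Note that $k\geq4Am$ and
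$m+\ell\leq2r$. Condition on $u\in\alpha$, pick $u_0\in\alpha_{3Am}$, and put
$t=c_3m$ and $\theta=\theta_{m+\ell,\,k+3Am}$. From $y$ we can produce a variable
whose law given $u$ is $P_u=u_0^{-1}u\,\theta$. Let $\bar P=\E\,P_u$. Since
$P_u=\theta$ for $u\in\alpha_{3Am}$, every event $E$ satisfies
$\bar P(E)\leq\theta(E)+\sqrt\eps$.

Take a value $u\notin\alpha_1$, so that $u_0^{-1}u\in G_k\setminus G_{k+1}$. The
event $E=\{P_u>e^t\theta\}$ satisfies $P_u(E)\geq d_t(P_u,\theta)$ and
$\bar P(E)\leq e^{-t}+e^{-\rho/2}$. By \eqref{eq:KL},
\[ D(P_u\Vert\bar P)\geq d_t(P_u,\theta)\cdot\min(t,\rho/2)-\log4. \]
Outside $\alpha_1$, the measure $P_u$ is determined by $Z_\alpha$. Using
\eqref{eq:MI} and Proposition \ref{prop:rare}, we obtain
\[ \Lim I(Z_\alpha;y\mid u\in\alpha)\geq
\eps\big(\eta\min(c_3m,\rho/2)-\log4\big). \]
As $m\geq\beta\rho-1$, this gives
$\eps\rho\leq C\eps+C\Lim I(Z_\alpha;y\mid u\in\alpha)$. By \eqref{eq:chain}, the
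isolated nodes contribute at most $CW+C\Lim I(u;y)$.

\smallskip
The proposition now follows from \eqref{eq:W} and \eqref{eq:Hu}.
\end{proof}

\section{Products of matrices}\label{sec:products}

\subsection{Precision lattices}

\begin{proof}[Proof of Theorem \ref{th:main}]
By Proposition \ref{prop:limit}, it is enough to show that $h_L<v$ implies
$h\leq h_L$. So assume that $h_L<v$. Fix $\beta>0$ and put
$r=\lceil\beta n\log(1/\mu_0)\rceil$. Since $\Gamma$ is not cyclic, we have
$\mu_0<1$, and $r\geq\ell$ for large $n$.

Each value of $w_n$ has probability at least $\mu_0^n\geq e^{-r/\beta}$, and this
remains true after conditioning on the coset $w_nG_{4Ar}$. We apply Proposition
\ref{prop:decode} to each of these conditional laws, with the sequence
$g_{n+1},g_{n+2},\ldots$ in place of $g_1,g_2,\ldots$ Averaging over the cosets
and using Proposition \ref{prop:invisible}, we get
\[ H(w_n\mid w_nG_{4Ar})\leq C\cdot\Lim I(w_n;x_N\mid T)=o(n). \]
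On the other hand, $H(w_nG_{4Ar})\leq H(x_n)+4Ar\log Q$. Adding these two
inequalities and dividing by $n$ gives
\[ h\leq h_L+4A\beta\log(1/\mu_0)\log Q. \]
It remains to let $\beta$ tend to $0$.
\end{proof}

\begin{rem}
Hypothesis (ii) cannot be dropped. If the entries of the $M_i$ lie in a closed
subfield $K'$ with $1<[K:K']<\infty$, then $L_n$ comes from a lattice over $K'$,
and $h_L\leq v/[K:K']$. The formula then fails whenever $h>v/[K:K']>0$. The field
in (ii) is the one that appears in Pink's description of compact subgroups
\cite{Pink}.
\end{rem}

For precision tracking, the theorem means that the shortest prefix-free encoding
of $L_n$ uses $n\min(h,v)/\log2+o(n)$ bits on average. Rounding the lattice up
saves only $o(n)$ bits, unless a number of digits proportional to $n$ is given
away.

\begin{cor}
Keep the hypotheses of Theorem \ref{th:main}. Let $L'_n$ be any random lattice
containing $L_n$, and let $t_n$ be the expected length of $L'_n/L_n$. Then
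\[ H(L'_n)\geq n\min(h,v)-(d\log q+1)\,t_n-o(n). \]
\end{cor}

\begin{proof}
A lattice has at most $q^{dt}$ sublattices of colength $t$. A nonnegative integer
variable of mean $t_n$ has entropy at most $t_n+1$. Hence
$H(L_n\mid L'_n)\leq(d\log q+1)\,t_n+1$.
\end{proof}

\subsection{Flags}

We now prove Theorem \ref{th:flag}. The $x_n$ are vertices of the Bruhat--Tits
building of $G$, which is a proper CAT(0) space. Since $v>0$, they escape at a
speed $\chi>0$. By the theorem of Karlsson and Margulis \cite{KM}, there is almost
surely a unit speed geodesic ray $\gamma$ from $o$ such that
$\operatorname{dist}(x_n,\gamma(\chi n))=o(n)$. By bounded convergence, the
expectation of this distance is also $o(n)$. The point $\xi$ is the endpoint of
$\gamma$. If $\xi_j$ denotes the point attached to $g_{j+1},g_{j+2},\ldots$, then
$\xi=w_j\xi_j$.

\smallskip
\noindent{\bf Entropy and Poisson boundary.}
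The Furstenberg entropy of $\nu$ is
\[ h_F=\E\log\frac{dg_1\nu}{d\nu}(\xi)=I(g_1;\xi). \]
We recall from \cite{KV} that $I(w_n;\xi)=nh_F$, and that $\xi$ realizes the
Poisson boundary if and only if $h_F=h$. So (a) and (b) follow from Theorem
\ref{th:main} once we know that $h_F=h_L$.

The number of vertices in a ball grows at most exponentially with the radius, so
$H(x_n\mid\xi)=o(n)$. Thus $nh_F\geq I(x_n;\xi)=H(x_n)-o(n)$, and $h_F\geq h_L$.
Conversely, $x_N$ tends to $\xi$ in the visual compactification, and mutual
information is lower semicontinuous. Hence
$h_F\leq\liminf_NI(g_1;x_N)\leq h_L$ by Proposition \ref{prop:limit}.

\smallskip
\noindent{\bf Dimension.}
Assume that $d=2$. The building is a tree with boundary $\mathbb P^1(K)$. We have
$\operatorname{dist}(o,go)=|g|$ and $v=\chi\log q$. The ball $B_k(\xi)$ of radius
$q^{-k}$ consists of the ends that lie beyond the vertex $\gamma(k)$. For
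$t\geq1$, put
\[ F_t=\inf_{k\geq t}\ \log\frac{g_1\nu(B_k(\xi))}{\nu(B_k(\xi))}. \]
The ratio is the conditional probability of the observed value of $g_1$ given
$B_k(\xi)$, divided by its unconditional probability. So $F_t$ is integrable by
Chung's maximal inequality \cite{Chu}, and $\E F_t\to h_F$ by martingale and
monotone convergence.

Given $k$, let $n$ be the largest integer with $\max_{j\leq n}|w_j|\leq k-t$.
Almost surely $n\sim k/\chi$. For $j\leq n$, the set $J_j=w_j^{-1}B_k(\xi)$ is a
ball around $\xi_j$ of radius at most $q^{-t}$. Since
$\nu(J_{j+1})=g_{j+1}\nu(J_j)$, the difference $\log\nu(J_{j+1})-\log\nu(J_j)$ is
at least the value of $F_t$ on the sequence shifted $j$ times. We sum over $j<n$,
apply Birkhoff's theorem, and let $t$ tend to infinity. This gives
\begin{equation}\label{eq:locdim}
\liminf_{k\to\infty}\frac{-\log\nu(B_k(\xi))}k\geq\frac{h_F}\chi
\qquad\text{almost surely.}
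\end{equation}
The expectation of $-\log\nu(B_k(\xi))$ is $H(\gamma(k))$, which equals
$H(x_{\lfloor k/\chi\rfloor})+o(k)=kh_F/\chi+o(k)$. By Fatou's lemma,
\eqref{eq:locdim} is therefore almost surely an equality. The lower local
dimension of $\nu$ is thus $h_F/(\chi\log q)=\min(1,h/v)$ almost everywhere. This
proves (c) and completes the proof of Theorem \ref{th:flag}.

\appendix

\section{Proof of Proposition \ref{prop:span}}\label{app}

Put $\mathcal E=\End_K(\g)$, and let $\mathcal A\subset\mathcal E$ be the subring
generated by the maps $X\mapsto g^{-1}Xg$ for $g\in S$. The finite dimensional
algebra $K\mathcal A$ contains the inverses of these maps, so it contains
$\Ad\Gamma$. By Burnside's theorem, $K\mathcal A=\mathcal E$. We fix a basis
$e_1,\ldots,e_f$ of $\mathcal E$ inside $\mathcal A$.

\subsection{A ring of traces}

Let $B$ be the subring of $K$ generated by the products $\tr(a)\tr(a')$ for
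$a,a'\in\mathcal A$.

\begin{lem}\label{lem:B}
There is an integer $b\geq0$ such that $B+\pi^{-b}\OK=K$.
\end{lem}

\begin{proof}
We first show that $B$ is unbounded. Otherwise the numbers $\tr(ae_i)$ are
bounded for $a\in\mathcal A$. As the trace form is nondegenerate, $\mathcal A$ is
then bounded. So $S^{-1}$ generates a relatively compact semigroup in $G$. Its
closure is a compact group, which contradicts the unboundedness of $\Gamma$.

Next, the fraction field $F$ of $B$ contains all the quotients
$\tr(a)/\tr(a')$ with $\tr(a')\neq0$. The coordinates $c_i$ of $a\in\mathcal A$
solve the nonsingular system $\sum_ic_i\tr(e_ie_j)=\tr(ae_j)$, so they lie in
$F$. Thus $F\mathcal A$ is an $F$-form of the matrix algebra $\mathcal E$. It
contains $\Ad\Gamma$, and its reduced trace takes values in $F$. Since
$\tr(\Ad M)=\tr(M)\tr(M^{-1})-1$, hypothesis (ii) shows that $F$ is dense in $K$.

Choose $z\in B$ with $\val(z)<0$. Put $K'=\Qp$ in characteristic zero and
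$K'=\mathbb F_p(\!(z^{-1})\!)$ in characteristic $p$. Then $K$ is finite over
$K'$, so $K'B$ is a closed subfield of $K$, and hence equals $K$. Therefore $B$
contains a basis of $K$ over $K'$. In characteristic $p$, we conclude because $B$
is a module over $\mathbb F_p[z]$, which is cocompact in $K'$. In characteristic
zero, the closure of $B$ is a $\mathbb Z_p$-module of full rank, so it is open.
Being stable under multiplication by $z$, it equals $K$.
\end{proof}

\subsection{Absorbing the traces}

We use a classical device of Razmyslov from the theory of polynomial identities
(see \cite{Row}). Consider the Capelli polynomial
\[ P(a_1,\ldots,a_f;y_0,\ldots,y_f)=\sum_{\sigma\in\mathfrak S_f}
\operatorname{sgn}(\sigma)\,y_0\,a_{\sigma(1)}\,y_1\cdots a_{\sigma(f)}\,y_f. \]
It does not vanish identically on $\mathcal E$. Indeed, if the $a_i$ are all the
matrix units, one can choose matrix units $y_i$ so that only the term
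$\sigma=\mathrm{id}$ survives. By multilinearity, $P$ does not vanish identically
on $\mathcal A$ either. The additive group $J$ generated by its values on
$\mathcal A$ is thus a nonzero two-sided ideal of $\mathcal A$. Since
$\mathcal E$ is simple, $KJ=\mathcal E$.

The polynomial $P$ is alternating in the $f=\dim\mathcal E$ variables $a_i$. So
every linear map $\varphi:\mathcal E\to\mathcal E$ satisfies
\[ \sum_{i=1}^fP(a_1,\ldots,\varphi(a_i),\ldots,a_f;y)
=\tr(\varphi)\,P(a_1,\ldots,a_f;y). \]
For $a,a'\in\mathcal A$, the map $\varphi(x)=axa'$ preserves $\mathcal A$ and has
trace $\tr(a)\tr(a')$. It follows that $J$ is a $B$-module.

We can now prove Proposition \ref{prop:span}. Let $X$ be primitive. Then $JX$ is
a $B$-module that contains a $K$-basis of $\g$. By Lemma \ref{lem:B}, there is an
integer $b\geq0$ with $\mathcal AX+\pi^{-b}\g_0=\g$. In particular, each class of
the finite group $\pi^{-b-A}\g_0/\pi^{-b}\g_0$ is represented by a finite sum of
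terms $\pm w^{-1}Xw$, where $w$ is a product of elements of $S$. These finitely
many congruences remain valid when $X$ is replaced by any nearby vector. Since
the set of primitive vectors is compact, finitely many such families of
congruences cover all cases. We take for $\ell$ a common bound on the integers
$b$, the numbers of terms and the lengths of the products. \qed

\end{document}
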